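\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{defn}{Definition}
\newtheorem{obs}{Observation}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\lca}{lca}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\inn}{int}

\title{$O(\log\log\log n)$-Competitive Online Search Trees on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic online algorithm for searching the vertices of an $n$-vertex tree that is $O(\log\log\log n)$-competitive in the rotation-based model of Bose, Cardinal, Iacono, Koumoutsos and Langerman. The best ratio known was $O(\log\log n)$, both in this model and in its special case of binary search trees, where it goes back to Tango trees. More precisely, our ratio is $O(\log\log h)$ on a tree of tree-depth $h$. The algorithm applies the Tango construction a second time, to the depths at which preferred paths are cut. The main ingredient is a new lower bound on the offline optimum that pays for this second level. Whether a constant ratio is possible remains open.
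\end{abstract}

\section{Introduction}

\subsection{Problem and Motivation}

A search tree that reorganizes itself can serve some sequences of requests much faster than any fixed tree. It is a long-standing problem to determine how close an online algorithm can come to the best reorganization in hindsight.

\paragraph{Searching Vertices of a Tree.}
Let $G$ be a tree on $n$ vertices. A query at a vertex $r$ reveals either that $r$ is the target or which component of $G-r$ contains the target. A strategy made of such queries is a \emph{search tree on $G$}. When $G$ is a path, it is a binary search tree (BST).

\paragraph{Adaptive Search Trees.}
Bose, Cardinal, Iacono, Koumoutsos and Langerman~\cite{BCIKL} introduced the \emph{general search tree (GST) model}, in which an algorithm maintains a search tree on $G$ and pays for pointer moves and rotations. They gave an online algorithm whose cost is within a factor $O(\log\log n)$ of the offline optimum. Their algorithm extends the Tango trees of Demaine, Harmon, Iacono and P\v{a}tra\c{s}cu~\cite{DHIP}, which achieve this ratio for BSTs.

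Any better ratio for all trees $G$ is also a better ratio for BSTs. There, the dynamic optimality conjecture of Sleator and Tarjan~\cite{ST} predicts a constant, but to our knowledge no ratio $o(\log\log n)$ has been proved for any algorithm.

\subsection{Our Results}

Let $\OPT(G,X)$ be the offline optimum for a search sequence $X$. The \emph{tree-depth} of $G$ is the least number of levels of a search tree on $G$. It is at most $\log n+1$, by centroid decomposition. Logarithms are binary, and iterated logarithms inside asymptotic bounds are taken to be at least $1$.

\paragraph{Lower Bound.}
We define the \emph{run bound}, a second-order version of Wilber's interleave bound, and prove that it is $O(\OPT(G,X)+n)$ (Theorem~\ref{thm:lb}). The bound is new for BSTs as well.

\paragraph{Upper Bound.}
We match the sum of the interleave bound and the run bound up to a triple-logarithmic factor.

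\begin{theorem}\label{thm:main}
There is a deterministic online GST algorithm that, on a tree $G$ with $n$ vertices and tree-depth $h$, serves every search sequence $X$ at cost
\[
O\bigl((\OPT(G,X)+n)\log\log h\bigr).
\]
In particular, it is $O(\log\log\log n)$-competitive on sequences of length $\Omega(n)$.
\end{theorem}

\begin{corol}
There is a deterministic online binary search tree that is $O(\log\log\log n)$-competitive on sequences of length $\Omega(n)$.
\end{corol}

As in~\cite{BCIKL}, only pointer moves and rotations are charged. The bookkeeping that selects them takes polynomial time, and we do not try to optimize it. The algorithm chooses its initial tree; starting from another tree adds a cost that does not depend on $X$.

We do not obtain a constant ratio, and we prove no lower bound on the best possible ratio. We do show that the factor $\log\log\log n$ cannot be improved by comparing with our lower bounds for a reference tree fixed in advance (Proposition~\ref{prop:limit}).

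\paragraph{Organization.}
The rest of the introduction covers earlier work and the idea of the proof. Section~\ref{sec:model} defines the model and the decomposition that both bounds use. Section~\ref{sec:lb} proves the lower bound, and Section~\ref{sec:ub} describes and analyzes the algorithm.

\subsection{Related Work}

\paragraph{Search trees on trees.}
From Bose et al.~\cite{BCIKL} we take the model, the notion of a Steiner-closed tree, and the plan of following preferred paths in a Steiner-closed reference tree. Berendsohn and Kozma~\cite{BK} extended splay trees to this model and proved static optimality for them. They also showed that Steiner-closed trees are at linear rotation distance from each other, which we use. For arbitrary search trees the distance can be $\Theta(n\log n)$~\cite{CLP}.

\paragraph{Dynamic optimality of binary search trees.}
The ratio $O(\log\log n)$ of Tango trees is shared by multi-splay trees~\cite{WDS} and chain-splay trees~\cite{Geo}. Recent work has brought the two main candidates for dynamic optimality to this ratio or near it. Chmel et al.~\cite{CHH} proved the ratio $O(\log\log n\,(\log\log\log n)^2)$ for splay trees. For Greedy, Guo, Pettie, Skora and Wan~\cite{GPSW} proved $2^{O(\sqrt{\log\log n})}$, and Lewenstein~\cite{Lew} improved this to $O(\log\log n)$.

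\paragraph{Lower bounds for binary search trees.}
Wilber~\cite{Wil} gave two lower bounds, the interleave bound and the funnel bound. Neither can certify a ratio $o(\log\log n)$. For the interleave bound this is due to Lecomte and Weinstein~\cite{LW}; see also~\cite{CCS,JLWY}, which study how these bounds behave when the keys are cut into strips. For the funnel bound it is a recent result of Cao, Qi and Wang~\cite{CQW}.

The work of Cao, Qi and Wang is the closest to our lower bound. They compose sequences so that each visit to a strip searches two keys. For the sequences they build, almost every visit contributes an extra independent rectangle, in the sense of~\cite{DHIKP}, at every level of the composition. The run bound counts visits of this kind in an arbitrary sequence. In general such a visit need not force extra work, and much of our proof deals with those that do not. A related phenomenon is that the interleave bound of a merge of two sequences is controlled by the bounds of the two sequences and their length, as shown by Balko et al.~\cite{Bol}.

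\subsection{From One Level to Two}

\paragraph{Where Tango Trees Lose.}
A Tango tree fixes a reference tree of depth $D=O(\log n)$, in which every node points toward the latest search below it. Each change of a pointer costs the optimum $\Omega(1)$, amortized. It costs the Tango tree $O(\log D)$, because a path of pointers has to be cut at a given depth.

Cutting at a given depth is itself a search problem with $D$ keys, so one may try to solve it with another Tango tree. Halve the range of depths recursively, as in the van Emde Boas decomposition~\cite{vEB}. Let every resulting block of the reference tree remember in one bit whether its latest pointer change was in its upper or its lower half. Each change of such a bit can be handled at cost $O(\log\log D)$. The question is whether the optimum pays for these changes.

\paragraph{Depth Order Is Not Key Order.}
Suppose that $G$ is a path. The subtrees hanging from a path of pointers lie on both sides of its endpoint, and the optimum can keep the two sides apart. It can then alternate between a subtree hanging high on the left and one hanging low on the right with no extra work, although a bit changes every time. So we cannot charge each bit change to its own rotation in the manner of Wilber's proof.

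\paragraph{Our Approach.}
We show that an alternation of this kind is the only way to avoid an extra rotation. Once the block is halved, the two sides no longer alternate, and the movement inside each half turns back more often than the movement in the whole block did. The number of these turns telescopes over the recursion, and at the last level it is at most the number of rotations. Thus the free bit changes, summed over all levels, also number $O(\OPT+n)$.

\section{Computation model}\label{sec:model}

Fix a tree $G$ with $n$ vertices. A vertex set is \emph{connected} if it induces a connected subgraph.

\begin{defn}[Search tree]
A search tree $T$ on $G$ consists of a root vertex $r$ whose subtrees are search trees on the components of $G-r$. We write $T_x$ for the vertex set of the subtree of $x$.
\end{defn}

The sets $T_x$ determine $T$. Every ordering of the vertices \emph{generates} a search tree, in which $T_x$ is the component containing $x$ after all vertices before $x$ are deleted.

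\begin{defn}[Rotation]
Let $c$ be a child of $p$ in $T$. The rotation that \emph{lifts $c$ over $p$} gives the search tree $T'$ in which $T'_c=T_p$, the set $T'_p$ is the component of $G[T_p]-c$ containing $p$, and $T'_x=T_x$ for all other $x$. Lifting $p$ over $c$ undoes it.
\end{defn}

\begin{defn}[GST model~\cite{BCIKL}]
A search for $x$ starts with a pointer at the root of the current search tree. An operation moves the pointer to a child or to the parent, or lifts the vertex at the pointer over its parent. The pointer must be at $x$ at some moment. The search costs one plus the number of operations. For $X=x_1,\dots,x_m$, let $\OPT(G,X)$ be the least total cost of serving $X$, over all initial trees.
\end{defn}

Every nonempty connected set $S$ has a unique vertex $x\in S$ with $S\subseteq T_x$. We call it $\tp(S)$. If $S'\subseteq S$ is connected and contains $\tp(S)$, then $\tp(S')=\tp(S)$. The definition of a rotation gives the following.

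\begin{obs}\label{obs:top}
Lifting $c$ over $p$ changes $\tp(S)$ if and only if $\tp(S)=p$ and $c\in S$. In that case the new top is $c$.
\end{obs}

Root $G$ at an arbitrary vertex. An \emph{outgoing edge} of a connected set $R$ joins a vertex of $R$ to one of its children in $G$ that is outside $R$.

\begin{defn}[Reference tree]
A \emph{reference tree} is a search tree $P$ on $G$ in which every subtree has at most one outgoing edge. We write $R_v=P_v$ and call it the \emph{region} of $v$. We write $d(v)$ for the depth of $v$ in $P$, with the root at depth $0$.
\end{defn}

The vertices outside a region $R$ that have a $G$-ancestor in $R$ form the \emph{far side} of $R$. The other vertices outside $R$ form its \emph{near side}. Each side is connected or empty, and no edge joins the two. Hence a connected set disjoint from $R$ lies on one side, and $R$ has at most two neighbors outside itself.

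\begin{obs}\label{obs:far}
If $K\subseteq R$ are regions, then a vertex outside $R$ on the far side of $K$ is on the far side of $R$.
\end{obs}

Fix a reference tree $P$ and a power of two $D\ge4$ such that all depths are at most $D-2$. From now on, ancestors, descendants and $\lca$ refer to $P$ unless stated otherwise. A vertex counts as its own ancestor and descendant.

\begin{defn}[Blocks and cells]
Let $u$ be a vertex and let $s\le D$ be a power of two dividing $d(u)$. The \emph{block} $(u,s)$ has \emph{height} $s$, and its members are the descendants $y$ of $u$ with $d(y)<d(u)+s$. Its \emph{cells} are the \emph{point cells} $\{y\}$ for its members $y$, and the \emph{region cells} $R_w$ for the descendants $w$ of $u$ at depth $d(u)+s$.
\end{defn}

The cells are connected and partition $R_u$. Two distinct vertices of $R_u$ lie in different cells exactly when their $\lca$ is a member of the block.

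The blocks form a tree. Its root is the block of height $D$, and its leaves are the blocks of height $1$. A block $(u,2s)$ has the \emph{upper child} $(u,s)$, and a \emph{lower child} $(v,s)$ for each descendant $v$ of $u$ at depth $d(u)+s$.

Every non-root vertex $v$ is the root of exactly one lower child. To describe it, let $s(v)$ be the largest power of two dividing $d(v)$, and let $u(v)$ be the ancestor of $v$ at depth $d(v)-s(v)$. Then
\[
B_v=(v,s(v))\quad\text{is a lower child of}\quad(u(v),2s(v)).
\]
The cells of the parent block that lie in $R_v$ are the cells of $B_v$.

We say that $v$ \emph{separates} $a$ from $b$ if $b$ is a member of $B_v$ and $a$ is an ancestor of $v$ with $d(u(v))\le d(a)<d(v)$. In that case the parent of $B_v$ is the smallest block containing $a$ and $b$, and $B_v$ is its child containing $b$.

\begin{obs}\label{obs:sep}
For given $a$ and $b$, at most one vertex separates $a$ from $b$.
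\end{obs}

\section{Lower bound}\label{sec:lb}

The first of our two quantities is a variant of the bound in~\cite{Wil,DHIP,BCIKL}. The second is new.

\begin{defn}[Interleave bound]
For a vertex $q$, list the searches of $X$ that lie in $R_q$, and count the consecutive pairs that lie in different cells of $(q,1)$. Let $I(P,X)$ be the sum of these counts over all $q$.
\end{defn}

\begin{defn}[Run bound]
For a non-root vertex $v$, list the searches of $X$ that lie in $R_{u(v)}$. A \emph{run} of $v$ is a maximal stretch of consecutive entries of this list that lie in $R_v$. The run is \emph{mixed} if it meets at least two cells of $B_v$. Let $J(P,X)$ be the total number of mixed runs of all non-root vertices.
\end{defn}

\begin{theorem}\label{thm:lb}
For every reference tree $P$ and every search sequence $X$,
\[
I(P,X)\le3\OPT(G,X)\qquad\text{and}\qquad J(P,X)\le99\OPT(G,X)+6n.
\]
\end{theorem}

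The proof occupies the rest of this section. After translating runs into properties of an optimal execution, we proceed in three steps.
\begin{enumerate}[(i)]
\item We identify rotations that can be charged to a vertex, so that each rotation is charged at most five times.
\item We describe what happens at a vertex during a period in which it is not charged.
\item We count these periods by a telescoping sum over the tree of blocks.
\end{enumerate}

\paragraph{Notation and Definitions.}
Take an optimal execution. When the pointer reaches $x_t$, the depth of $x_t$ in the search tree is at most the number of operations made so far in that search. At that moment, insert rotations that lift $x_t$ to the root, and then undo them. We obtain a sequence of search trees, indexed by \emph{times} $0,\dots,N$, with
\[
N\le3\OPT(G,X).
\]
Consecutive trees differ by one rotation, and $x_1,\dots,x_m$ are at the root at some nondecreasing sequence of times. All tops in this section refer to these trees.

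The \emph{position} of a block $(u,s)$ is the cell that contains $\tp(R_u)$. A \emph{stay} of the block is a maximal interval of times with the same position. If lifting $c$ over $p$ changes the position, then $\lca(p,c)$ is a member of the block. Therefore
\begin{equation}\label{eq:unit}
\text{the blocks of height $1$ change position at most $N$ times in total.}
\end{equation}
Each pair counted by $I(P,X)$ forces such a change between its two searches, so $I(P,X)\le N$. This proves the first inequality.

Now let $v$ be a non-root vertex and $u=u(v)$.

\begin{defn}[Visits and moves]
A \emph{visit} to $v$ is a maximal interval of times during which $\tp(R_u)\in R_v$. A \emph{move} of $v$ is a rotation that changes the position of $B_v$. The move is \emph{hidden} if $\tp(R_u)\notin R_v$ just before it. A visit is \emph{active} if it contains a move.
\end{defn}

During a visit, $\tp(R_u)=\tp(R_v)$, so $B_v$ and its parent block have the same position. By Observation~\ref{obs:top}, a move that is not hidden takes place inside a visit. Let $k_v$ be the number of active visits to $v$.

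Between two searches of a mixed run that lie in different cells, there is a move of $v$. Between two runs there is a search in $R_u\setminus R_v$, at whose time no visit is in progress. So different mixed runs give different moves, and no two of these moves are in the same visit. Hence
\begin{equation}\label{eq:J}
J(P,X)\le\sum_v\bigl(k_v+\text{number of hidden moves of }v\bigr).
\end{equation}

\begin{defn}[Crossing rotation]
A rotation is \emph{crossing for $v$} if its two vertices are some $y\in R_v$ and $y'\in R_u\setminus R_v$, and one of the following holds:
\begin{enumerate}[(a)]
\item $y$ is a member of $B_v$;
\item $y$ is the top of a region cell of $B_v$, but $y\ne\tp(R_v)$.
\end{enumerate}
\end{defn}

Since $y'\notin R_v$, the rotation changes neither of the tops in (b).

\paragraph{Proof of Step (i).}

\begin{lemma}\label{lem:charge}
Each rotation is a hidden move of at most one vertex, and is crossing for at most four vertices.
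\end{lemma}

\begin{proof}
All tops are taken just before the rotation, which lifts $c$ over $p$.

Suppose that it is a hidden move of $v$. Then $b=\lca(p,c)$ is a member of $B_v$. Let $a$ be the deepest ancestor of $b$ with $\tp(R_a)\ne p$. Since $\tp(R_v)=p$ and $\tp(R_{u(v)})\ne p$, the vertex $v$ separates $a$ from $b$. The rotation determines $a$ and $b$, so it determines $v$ by Observation~\ref{obs:sep}.

Suppose that it is crossing for $v$. Fix which of $p,c$ is $y$, and which of (a), (b) holds; there are four choices. Let $a=\lca(p,c)$. In case (a), $v$ separates $a$ from $y$. In case (b), let $b$ be the deepest ancestor of $y$ with $\tp(R_b)\ne y$. The two conditions in (b) say that $b$ is a member of $B_v$, so $v$ separates $a$ from $b$. Each choice therefore determines $v$.
\end{proof}

\paragraph{Proof of Step (ii).}
Let $V$ and $V'$ be consecutive active visits to $v$. The \emph{gap} between them is the interval of times from just after the last move in $V$ to just before the first move in $V'$. The gap is \emph{charged} if it contains a hidden move of $v$ or a rotation that is crossing for $v$. Otherwise it is \emph{free}. Let $g_v$ be the number of charged gaps of $v$. The gaps of one vertex are disjoint, so Lemma~\ref{lem:charge} gives
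\begin{equation}\label{eq:g}
\sum_v g_v\le5N.
\end{equation}

A free gap contains no move of $v$, so it is a stay of $B_v$ at some cell $K$. Let $K^-$ and $K^+$ be the positions of $B_v$ just before and just after this stay. Let $Y$ be the position of the parent block just after $V$ ends, and let $Z$ be its position just before $V'$ begins. Thus the parent block passes through the positions
\[
K^-,\;K,\;Y,\;\dots,\;Z,\;K,\;K^+,
\]
where $K^-$ and $K^+$ lie in $R_v$, while $Y$ and $Z$ lie in $R_u\setminus R_v$.

\begin{lemma}\label{lem:free}
In a free gap, $K$ is a region cell. The cells $K^-$ and $K^+$ lie on one side of $K$, and $Y$ and $Z$ lie on the other.
\end{lemma}

\begin{proof}
The rotation that ends $V$ lifts a vertex of $Y$ over a vertex of $K$. If $K$ were a point cell, this rotation would be crossing by (a). So $K$ is a region cell.

Since $K$ has only two sides, it suffices to show that no side contains both one of $K^-,K^+$ and one of $Y,Z$. Suppose that some side does, and let $C$ be its intersection with $R_u$. This is an intersection of connected sets in a tree, so it is connected.

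If $K^-\subseteq C$, then just before the gap $\tp(R_u)$ lies in $K^-$, and so it equals $\tp(C)$. The move that starts the gap involves a vertex of $K$, so it does not change $\tp(C)$. Hence $\tp(C)\in R_v$ at the first time of the gap. Symmetrically, if $K^+\subseteq C$, then $\tp(C)\in R_v$ at the last time of the gap. On the other hand, at the time of the gap when $\tp(R_u)$ lies in whichever of $Y,Z$ is contained in $C$, we have $\tp(C)\notin R_v$.

So some rotation in the gap changes $\tp(C)$, in one direction or the other, between a vertex $y\in C\cap R_v$ and a vertex $y'\in C\setminus R_v$. The cell of $B_v$ containing $y$ is not $K$, so it is contained in $C$, and $y$ is its top. Also $y\ne\tp(R_v)$, because $\tp(R_v)\in K$ throughout the gap. Thus the rotation is crossing, by (a) or by (b), and the gap is not free.
\end{proof}

Call a free gap \emph{far} or \emph{near} according to the side of $K$ that contains $K^-$ and $K^+$. Let $e_v$ be the number of far gaps of $v$, plus the number of active visits to $v$ that are both preceded and followed by a near gap.

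Suppose that $k_v\ge1$ and that there are $f$ far gaps. The near gaps form at most $g_v+f+1$ maximal stretches of consecutive gaps, so their number is at most $(e_v-f)+(g_v+f+1)$. There are $k_v-1$ gaps in all, and $f\le e_v$. Therefore
\begin{equation}\label{eq:k}
k_v\le2e_v+2g_v+2,
\end{equation}
which also holds when $k_v=0$.

\paragraph{Proof of Step (iii).}
It remains to bound $\sum_v e_v$.

\begin{defn}[Bounce]
A stay of a block at a region cell $K$ is a \emph{bounce} if the previous position and the next position both exist and lie on the far side of $K$. Let $\beta(B)$ be the number of bounces of the block $B$.
\end{defn}

\begin{lemma}\label{lem:bounce}
Let $B$ be a block of height at least $2$ with upper child $B^\uparrow$, and let $v$ range over the roots of its lower children. Then
\[
\beta(B^\uparrow)+\sum_v\beta(B_v)-\beta(B)\;\ge\;\sum_v(e_v-2g_v-2).
\]
\end{lemma}

\begin{proof}
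A bounce of $B$ is at a region cell $K$ contained in some $R_v$, and takes place during a visit to $v$. We distinguish three cases according to its two neighboring positions.

\emph{Both lie in $R_v$.} Then the same interval of times is a bounce of $B_v$, and it lies inside one visit.

\emph{Neither lies in $R_v$.} Then the stay is an entire visit to $v$, which is not active. The visits to $v$ are exactly the stays of $B^\uparrow$ at its region cell $R_v$. By Observation~\ref{obs:far}, this one is a bounce of $B^\uparrow$.

\emph{Exactly one lies in $R_v$.} Then the stay is the first or the last stay of an active visit. If the adjacent gap is free, the two neighboring positions are $Z$ and $K^+$, or $K^-$ and $Y$. By Lemma~\ref{lem:free} these lie on opposite sides of $K$, which is impossible for a bounce. So the stay is next to a charged gap, or begins the first active visit, or ends the last one. For each $v$ there are at most $2g_v+2$ such bounces.

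The first two cases map bounces of $B$ injectively to bounces of its children. We now find $e_v$ further bounces for each $v$.

A far gap is a bounce of $B_v$ by definition. It does not lie inside one visit, so it does not arise from the first case. An active visit between two near gaps is entered from a cell $Z$ and left to a cell $Y$. By Lemma~\ref{lem:free}, each of these lies outside $R_v$ and on the far side of a region cell inside $R_v$. By Observation~\ref{obs:far}, the visit is a bounce of $B^\uparrow$. It is active, so it does not arise from the second case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Sum Lemma~\ref{lem:bounce} over all blocks of height at least $2$. On the right, each non-root vertex appears once. The left side telescopes to the number of bounces of the blocks of height $1$, minus that of the root block. By~\eqref{eq:unit} this is at most $N$. Hence
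\[
\sum_v e_v\le N+\sum_v(2g_v+2).
\]
With~\eqref{eq:k} and~\eqref{eq:g} we obtain
\[
\sum_v k_v\le2N+3\sum_v(2g_v+2)\le32N+6n.
\]
By Lemma~\ref{lem:charge} there are at most $N$ hidden moves. So~\eqref{eq:J} gives $J(P,X)\le33N+6n$, and $N\le3\OPT(G,X)$.
\end{proof}

\section{Two-Level Tango Trees on Trees}\label{sec:ub}

We now give an online algorithm of cost $O\bigl(m+(I(P,X)+J(P,X)+n)\log\log D\bigr)$.

\paragraph{Preferred paths.}
It is convenient for all paths to reach depth $D$. Attach to each vertex $x$ of $P$ a path of new \emph{padding nodes} that ends in a leaf $\hat x$ at depth $D$. Call the resulting tree $\hat P$. We extend the definitions of blocks, their members and $B_v$ to all nodes of $\hat P$ of depth less than $D$.

Every non-leaf node has a \emph{preferred child}, initially its padding child. A \emph{preferred path} starts at the root or at a non-preferred child, and follows preferred children down to depth $D$. The one that starts at the root is the \emph{main path}. To search for $x$, we change preferred children until the main path ends at $\hat x$.

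\paragraph{High-level overview.}
We represent each preferred path by a list of $O(\log D)$ blocks, and each of these blocks by such a list in turn. Every list is kept in a balanced tree. A change of a preferred child or of a block's bit splits and concatenates a constant number of lists, so it alters only $O(\log\log D)$ nodes at the top of the structure. A general lemma turns such a structure into a search tree on $G$ that can be updated at the same cost.

\paragraph{Roadmap.}
Subsection~\ref{sub:steiner} collects facts about Steiner-closed sets, and Subsection~\ref{sub:ref} builds the reference tree. Subsection~\ref{sub:hier} proves the general lemma, and Subsection~\ref{sub:lists} describes the lists. Subsection~\ref{sub:alg} states the algorithm and bounds its cost. Subsection~\ref{sub:limit} shows where the method stops.

\subsection{Steiner closed sets and trees}\label{sub:steiner}

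For a vertex set $A$, let $\cl(A)$ consist of $A$ and all vertices $w$ such that at least three components of $G-w$ meet $A$. Following~\cite{BCIKL}, we call $A$ \emph{Steiner-closed} if $\cl(A)=A$. Equivalently, every component of $G-A$ has at most two neighbors in $A$.

The vertices added by $\cl$ are branching vertices of the smallest subtree containing $A$. Hence $\cl(A)$ is Steiner-closed, has at most $2|A|$ elements, and lies in every connected set that contains $A$.

\begin{lemma}\label{lem:order}
If $A\subseteq A'$ are Steiner-closed, then the vertices of $A'\setminus A$ can be added to $A$ one at a time so that every intermediate set is Steiner-closed.
\end{lemma}

\begin{proof}
It suffices to add one vertex. Take $x\in A'\setminus A$, and let $C$ be its component in $G-A$. If $C$ has at most one neighbor in $A$, add $x$. If it has two neighbors $a$ and $b$, let $w\in C$ be the common vertex of the three paths between $a$, $b$ and $x$. Then $w\in\cl(A')=A'$. Since $w$ lies on the path from $a$ to $b$, the set $A\cup\{w\}$ is Steiner-closed.
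\end{proof}

A search tree $T$ is \emph{Steiner-closed}, or \emph{$2$-cut}, if every set $T_x$ has at most two neighbors outside itself. (The equivalence with the definition of~\cite{BCIKL} is shown in~\cite{BK}.) We use the following result, which is the case $k=2$ of the rotation theorem for $k$-cut trees in~\cite{BK}.

\begin{theorem}[Berendsohn and Kozma~\cite{BK}]\label{thm:BK}
Given two $2$-cut search trees on the same tree with $\ell$ vertices, one can be transformed into the other by $O(\ell)$ pointer moves and rotations at the pointer, starting with the pointer at the root.
\end{theorem}

\begin{corol}\label{cor:top}
Let $T$ and $T'$ be Steiner-closed search trees on $G$. Let $U$ be a nonempty set that is closed under taking parents in both trees, and suppose that $T_x=T'_x$ for all $x\notin U$. Then $T$ can be transformed into $T'$ by $O(|U|)$ operations that start and end with the pointer at the root.
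\end{corol}

\begin{proof}
Each component of $G-U$ is a set $T_x$, so it has one or two neighbors in $U$. Delete the components with one neighbor, and replace each component with two neighbors by an edge. This gives a tree $G'$ on $U$. The restrictions of $T$ and $T'$ to $U$ are search trees on $G'$. They are $2$-cut, because $T_x\cap U$ has the same outside neighbors in $G'$ as $T_x$ has in $G$.

Apply Theorem~\ref{thm:BK} to these restrictions, and perform the same operations on $T$. A rotation of two vertices of $U$ acts on the restriction as the same rotation, and does not change $T_x$ for $x\notin U$. So the result is $T'$. Returning the pointer to the root takes fewer than $|U|$ moves.
\end{proof}

\subsection{Building the Reference tree}\label{sub:ref}

The next lemma is a rooted version of the height-doubling construction of Steiner-closed trees in~\cite{BCIKL}.

\begin{lemma}\label{lem:ref}
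If $G$ has tree-depth $h$, then it has a reference tree with at most $2h$ levels.
\end{lemma}

\begin{proof}
Let $Q$ be a search tree with $h$ levels. We build $P$ from the top. Let $R$ be a region with at most one outgoing edge, and let $x$ be the top of $R$ in $Q$. If $R$ has no outgoing edge, choose $w=x$ as its root. If it has one, leaving from $e\in R$, choose as root the lowest common ancestor $w$ of $x$ and $e$ in $G$.

The component of $G[R]-w$ that contains the $G$-parent of $w$, if there is one, does not contain $e$. Its only outgoing edge therefore leads to $w$. The outgoing edges of the other components are outgoing edges of $R$. So every component again has at most one.

If $w\ne x$, then the component containing $x$ lies below $w$ in $G$ and does not contain $e$. It has no outgoing edge, so $x$ is chosen as its root. In all cases, the regions two levels below $R$ avoid $x$, and their tops in $Q$ are strictly deeper than $x$. Hence $P$ has at most $2h$ levels.
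\end{proof}

A suitable $Q$ can be found in linear time~\cite{Sch}. We use this $P$, and let $D$ be the least power of two with $D\ge2h+1$. Then $D\ge4$ and $D=O(h)$.

\subsection{From hierarchies to search trees}\label{sub:hier}

For a vertex $a$, let $\partial_a$ be the set of neighbors of $R_a$ outside $R_a$. For a padding node $a$ attached to $x$, put $R_a=\emptyset$ and $\partial_a=\{x\}$. In both cases $|\partial_a|\le2$, and $R_a\cup\partial_a$ is connected and contains $R_z\cup\partial_z$ for every descendant $z$ of $a$.

A \emph{segment} $[a,z]$ is the part of a preferred path from a node $a$ to a proper descendant $z$. It is a \emph{unit segment} if $z$ is a child of $a$. The following structure is in the spirit of top trees~\cite{AHLT}.

\begin{defn}[Hierarchy]
A \emph{hierarchy} for the current preferred paths is a rooted tree whose nodes, called \emph{pieces}, are of three kinds.
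\begin{itemize}
\item Each preferred path has a \emph{path piece}. Its only child is the segment formed by the whole path. The path piece of the main path is the root.
\item A piece that is a non-unit segment $[a,z]$ has two children $[a,y]$ and $[y,z]$, for some $y$.
\item A piece that is a unit segment $[a,z]$ has as children the path pieces of the paths that start at the other children of $a$.
\end{itemize}
\end{defn}

Thus a hierarchy amounts to a binary tree over the unit segments of each preferred path. Each piece $\eta$ has a set $\tau(\eta)$ of \emph{terminals} and an \emph{interior} $\inn(\eta)$. For the path piece of a path starting at $c$, they are $\partial_c$ and $R_c$. For a segment they are
\[
\tau[a,z]=\cl(\partial_a\cup\partial_z),\qquad
\inn[a,z]=(R_a\setminus R_z)\setminus\tau[a,z].
\]
Let $\nu(\eta)$ be the set of vertices of $\inn(\eta)$ that are not in the interior of any child of $\eta$.

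\begin{lemma}\label{lem:piece}
For every piece $\eta$:
\begin{enumerate}[(a)]
\item $\tau(\eta)$ is Steiner-closed, and $\inn(\eta)$ is a union of components of $G-\tau(\eta)$;
\item the interiors of the children of $\eta$ are disjoint subsets of $\inn(\eta)$;
\item $\tau(\eta)\cup\nu(\eta)$ is Steiner-closed, has at most $12$ elements, and contains the terminals of every child.
\end{enumerate}
\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{eq:tau}
\tau[a,z]\subseteq(R_a\cup\partial_a)\setminus R_z.
\end{equation}
Indeed, $R_a\cup\partial_a$ is connected and contains $\partial_a\cup\partial_z$. Moreover $\partial_a\cup\partial_z$ is disjoint from $R_z$, and for $w\in R_z$ at most two components of $G-w$ reach outside $R_z$.

Part (a) is immediate for a path piece. For a segment, an edge leaving $R_a\setminus R_z$ either ends in $\partial_a$ or starts in $\partial_z$. So every neighbor of the interior outside the interior is a terminal. We check (b) and (c) for each kind of piece.

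\emph{Path piece.} Let its child be $[c,\hat x]$. By~\eqref{eq:tau}, $\tau(\eta)\cup\nu(\eta)=\tau[c,\hat x]$, and the claims follow.

\emph{Unit segment $[a,z]$.} If $a$ is a padding node, the interior is empty and there are no children. Otherwise $a\in\partial_z$, and $\partial_c\subseteq\partial_a\cup\{a\}$ for every child $c$ of $a$. The set $\partial_a\cup\{a\}$ is Steiner-closed: the components of its complement inside $R_a$ are regions, and every other component has only one neighbor in it. So $\tau[a,z]=\partial_a\cup\{a\}$. The interior is the disjoint union of the regions of the other children of $a$, and $\nu(\eta)=\emptyset$.

\emph{Segment $[a,z]$ with children $[a,y]$ and $[y,z]$.} Let $M=\tau[a,y]\cup\tau[y,z]$. We claim that
\[
M=\cl(\partial_a\cup\partial_y\cup\partial_z).
\]
The inclusion $\subseteq$ is clear. For the converse, suppose that $w\notin\partial_y$ and that three components of $G-w$ meet $\partial_a\cup\partial_y\cup\partial_z$. If $w\in R_y$, every component that meets $\partial_a$ also meets $\partial_y$, so $w\in\tau[y,z]$. If $w\notin R_y$, the connected set $R_y\cup\partial_y$ lies in one component, which thus contains both $\partial_z$ and the nonempty set $\partial_y$. So $w\in\tau[a,y]$. This proves the claim. In particular, $M$ is Steiner-closed, contains $\tau[a,z]$, and has at most $12$ elements.

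By~\eqref{eq:tau}, $\tau[a,y]$ is disjoint from $R_y$, and $\tau[y,z]\setminus R_y\subseteq\partial_y\subseteq\tau[a,y]$. The interiors of the two children are therefore $(R_a\setminus R_y)\setminus M$ and $(R_y\setminus R_z)\setminus M$, which gives (b). Since $M\subseteq(R_a\cup\partial_a)\setminus R_z$, we get $\nu(\eta)=M\setminus\tau[a,z]$, which gives (c).
\end{proof}

The root piece has no terminals, and its interior is all of $G$. So by (b) the sets $\nu(\eta)$ partition the vertices. Order each $\nu(\eta)$ as in Lemma~\ref{lem:order}, by a rule that depends only on $\tau(\eta)$ and $\nu(\eta)$. List the pieces of a hierarchy $H$ with parents before children, concatenate their sets $\nu(\eta)$, and let $T(H)$ be the search tree generated by this ordering.

An \emph{update of size $k$} changes a hierarchy as follows. It removes a set of at most $k$ pieces that is closed under taking parents. It then reassembles the remaining subtrees, unchanged, under at most $k$ new pieces. The result may be a hierarchy for different preferred paths.

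\begin{lemma}\label{lem:sim}
The tree $T(H)$ is Steiner-closed and does not depend on how the pieces are listed. If the main path ends at $\hat x$, its root is $x$. If $H'$ is obtained from $H$ by an update of size $k$, then $T(H)$ can be transformed into $T(H')$ by $O(k)$ operations that start and end with the pointer at the root.
\end{lemma}

\begin{proof}
When the ordering reaches $\nu(\eta)$, all of $\tau(\eta)$ has appeared, by (c) and induction. No vertex of $\inn(\eta)$ has appeared, by (b). So by (a), for $y\in\nu(\eta)$ the set $T(H)_y$ is the component containing $y$ after deleting $\tau(\eta)$ and the vertices of $\nu(\eta)$ that precede $y$. This deleted set is Steiner-closed, so $T(H)_y$ has at most two outside neighbors. Moreover, $T(H)_y$ depends only on $\tau(\eta)$ and $\nu(\eta)$. This proves the first statement. The second holds because the root piece has $\nu=\{x\}$.

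For the third, let $U$ be the union of the sets $\nu(\eta)$ over the removed pieces, so $|U|\le12k$. The surviving pieces keep their sets $\tau$ and $\nu$. Hence $U$ is also the union over the new pieces, and $T(H)_y=T(H')_y$ for $y\notin U$. Listing the removed pieces first in $H$, and the new pieces first in $H'$, shows that $U$ is closed under taking parents in both search trees. Now apply Corollary~\ref{cor:top}.
\end{proof}

\subsection{Maintaining preferred paths with lists of blocks}\label{sub:lists}

The \emph{segment of a block} $B=(u,s)$ starts at $u$ and follows $s$ preferred children. If $s\ge2$, it is the concatenation of the segments of the upper child $B^\uparrow$ and of one lower child, which we call $B^\downarrow$.

Every block of height at least $2$ has a \emph{bit}, either up or down, and initially up. The bit \emph{selects} $B^\uparrow$ or $B^\downarrow$, respectively. The \emph{list} of a block is defined by
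\[
L(B)=\begin{cases}
B&\text{if $B$ has height $1$},\\
L(B^\uparrow),\;B^\downarrow&\text{if the bit of $B$ is up},\\
B^\uparrow,\;L(B^\downarrow)&\text{if the bit of $B$ is down}.
\end{cases}
\]
The list of the main path is the list of the root block. The list of any other preferred path, starting at $c$, is $B_{c_1},B_{c_2},\dots$, where $c_1=c$ and $c_{i+1}$ is the end of the segment of $B_{c_i}$. The heights in this list strictly increase, and it stops at depth $D$. Every list has at most $\log D+1$ entries, and their segments tile the segment or path that it represents.

We build the hierarchy as follows. Store the list of each preferred path at the leaves of a red--black tree. Replace each leaf $B$ of height at least $2$ by a red--black tree storing $L(B)$, and continue recursively. A block of height $1$ becomes its unit segment.

A red--black tree on $\ell$ leaves can be split between two leaves, and two such trees can be concatenated, in $O(\log\ell)$ time~\cite{Tar}. These operations dismantle and create $O(\log\ell)$ nodes, including the paths from these nodes to the roots, and reuse all other subtrees intact.

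Call a block \emph{exposed} if it is the root block or is selected by the bit of an exposed block. There is one exposed block of each height, and the list of an exposed block is a contiguous part of the list of the main path. We use two operations.
\begin{itemize}
\item A \emph{flip} reverses the bit of an exposed block of height at least $2$.
\item A \emph{switch at $q$}, where $(q,1)$ is exposed, changes the preferred child of $q$.
\end{itemize}

\begin{lemma}\label{lem:ops}
A flip or a switch can be carried out by an update of size $O(\log\log D)$.
\end{lemma}

\begin{proof}
The bit of an exposed block affects only the lists of exposed blocks. If $(q,1)$ is exposed, the preferred child of $q$ affects only the segments and lists of the blocks having $q$ as a member, and these are the exposed blocks. No exposed block of height at least $2$ is an entry of a stored list. So the only stored lists that are affected are those named below.

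Flipping $B$ from up to down changes the list of the main path from
\[
\Lambda_1,\;L(B^\uparrow),\;B^\downarrow,\;\Lambda_2
\qquad\text{to}\qquad
\Lambda_1,\;B^\uparrow,\;L(B^\downarrow),\;\Lambda_2.
\]
Split the tree of the main path into the four parts on the left. The tree on $L(B^\uparrow)$ becomes the tree of the new entry $B^\uparrow$. The entry $B^\downarrow$ already carries a tree on $L(B^\downarrow)$, which we use as the third part on the right. Then concatenate. The opposite flip is symmetric.

For a switch at $q$ from $z$ to $z'$, write the list of the main path as $\Lambda_1,(q,1),\Lambda_2$. The entries of $\Lambda_2$ are lower children, so they have the form $B_v$, and they tile the main path from $z$ onward. Hence $\Lambda_2$ is exactly the list that the path starting at $z$ must have after the switch. By the same reasoning, the new list of the main path is $\Lambda_1,(q,1),\Lambda_2'$, where $\Lambda_2'$ is the list stored for the path starting at $z'$. So we split on both sides of $(q,1)$, exchange the trees on $\Lambda_2$ and $\Lambda_2'$, and concatenate. We also replace the unit segment $[q,z]$ by $[q,z']$, and the path piece at $z'$ by one at $z$. The path pieces at the other children of $q$ survive with their subtrees.

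In both cases we perform $O(1)$ splits and concatenations on lists of length $O(\log D)$, and change $O(1)$ further pieces. The removed pieces, together with the root piece, are closed under taking parents.
\end{proof}

\subsection{Our Algorithm}\label{sub:alg}

The algorithm maintains the hierarchy $H$ of the previous subsection and the search tree $T(H)$. To search for $x$, it repeats the following steps until the main path ends at $\hat x$.
\begin{enumerate}
\item Let $q$ be the deepest node of the main path that is an ancestor of $\hat x$. It has at least two children in $\hat P$, so it is a vertex of $G$.
\item Go through the blocks of height at least $2$ that have $q$ as a member, by decreasing height. Flip each one whose bit does not select the child containing $q$.
\item Switch at $q$ to the child that is an ancestor of $\hat x$.
\end{enumerate}
Since $q$ is on the main path, the child containing $q$ in Step~2 is always $B^\uparrow$ or $B^\downarrow$. Each block is therefore exposed when its turn comes, and $(q,1)$ is exposed in Step~3. By Lemma~\ref{lem:sim}, the search ends with $x$ at the root.

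\paragraph{Bounding the cost.}
Let $S$ and $F$ be the total numbers of switches and flips.

\begin{lemma}\label{lem:count}
We have $S\le I(P,X)+n$ and $F\le2\bigl(J(P,X)+S+n\bigr)$.
\end{lemma}

\begin{proof}
Only searches in $R_q$ can switch at $q$. Apart from the first one, such a search does so exactly when it lies in a different cell of $(q,1)$ than the previous search in $R_q$. This gives the bound on $S$.

All bits start up, so $F$ is at most twice the number of flips from up to down. Consider such a flip of a block $B=(u,2s)$. It prepares a switch at a member $q$ of a lower child $B_v$, during the search for some $x_t$. The bit of $B$ records whether the latest switch at a member of $B$ was in the upper child. So there are three cases.

\emph{There was no earlier switch in $B$.} This happens at most once for each $v$, and so at most $n$ times in all.

\emph{The latest switch in $B$ was at a member $q'$ of $B^\uparrow$, during the same search.} The switches of a search proceed downward along a path, so $q'$ is the switch just before $q$ in this search. The vertex $v$ separates $q'$ from $q$. By Observation~\ref{obs:sep}, this case occurs at most once per switch.

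\emph{The latest switch in $B$ was in $B^\uparrow$, during the search for $x_{t'}$ with $t'<t$.} After that search the segment of $B$ leads toward $\hat x_{t'}$, and it remains unchanged until the switch at $q$. It passes through $q$, so $\hat x_{t'}$ and $\hat x_t$ lie under different children of $q$. Thus $x_{t'}$ and $x_t$ lie in different cells of $B_v$.

The searches in $R_u$ between $t'$ and $t$ make no switch in $B$, so they also lie in $R_v$. Hence $x_{t'}$ and $x_t$ belong to one run of $v$, and this run is mixed. It starts at $t'$: had the previous search in $R_u$ been in $R_v$, the search for $x_{t'}$ would have made no switch in $B^\uparrow$.

Finally, between two flips of $B$ from up to down there is a switch in $B^\uparrow$, so different flips of $B$ in this case have different values of $t'$. They therefore give different mixed runs, and this case occurs at most $J(P,X)$ times.
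\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:sim} and~\ref{lem:ops}, the algorithm costs $m+O((S+F)\log\log D)$. By Lemma~\ref{lem:count}, this is
\begin{equation}\label{eq:cost}
m+O\bigl((I(P,X)+J(P,X)+n)\log\log D\bigr).
\end{equation}
Theorem~\ref{thm:lb} gives $I(P,X)+J(P,X)=O(\OPT(G,X)+n)$. Also $m\le\OPT(G,X)$, and $D=O(h)$ by Lemma~\ref{lem:ref}. This proves the cost bound. For the competitive ratio, use $h\le\log n+1$, and note that $n=O(\OPT(G,X))$ when $m=\Omega(n)$.
\end{proof}

\subsection{Limits of the method}\label{sub:limit}

By Theorem~\ref{thm:lb} and~\eqref{eq:cost}, the quantity $I(P,X)+J(P,X)+m$ determines the optimum up to a factor $O(\log\log\log n)$ when $m=\Omega(n)$. This factor is the best possible for a fixed reference tree.

\begin{prop}\label{prop:limit}
Let $G$ be a path on $n$ vertices and let $P$ be any reference tree. There are arbitrarily long sequences $X$ with $I(P,X)+J(P,X)\le3m$ and $\OPT(G,X)=\Omega(m\log\log\log n)$.
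\end{prop}

\begin{proof}
The tree $P$ is binary, so it has a root-to-leaf path with at least $\log n$ vertices. Mark the vertices of this path whose depth is a power of two. There are $k=\Omega(\log\log n)$ of them. By Wilber's bit-reversal bound~\cite{Wil}, there are arbitrarily long sequences $X$ of marked vertices with $\OPT(G,X)=\Omega(m\log k)$.

A pair of searches counted by $I(P,X)$ at $q$ must include a search for $q$ itself, so $I(P,X)\le2m$. The members of $B_v$ have depths in $[d(v),d(v)+s(v))$, and only $d(v)$ can be a power of two in this range. So $B_v$ has no marked member other than possibly $v$, and all other searches in $R_v$ lie in a single cell of $B_v$. Every mixed run of $v$ thus contains a search for $v$, and $J(P,X)\le m$.
\end{proof}

The natural next step would be to replace the red--black trees by a third Tango level. Our argument does not extend to it. A switch exchanges the part of the list after $(q,1)$ and keeps the part before it. The places where the kept part is later split then depend on which continuation is attached, and we know of no lower bound that pays for these splits. It remains open whether the ratio can be lowered to $O(\log^*n)$ or to a constant, for general trees as well as for paths.

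\end{document}
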